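\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Heat kernel estimates on hyperbolic covers]{Sharp heat kernel estimates on hyperbolic covering manifolds with mixed boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two-sided heat kernel estimates, at all times and locations, on every regular cover of a compact manifold whose deck group is non-elementary hyperbolic. The boundary condition may be Neumann, Dirichlet or mixed. This class contains the periodic tree-like manifolds with infinitely many ends, and the universal covers of all closed negatively curved manifolds. When the distance is at most a fixed multiple of the time, the upper and lower bounds differ only by a constant factor. The proof uses an $h$-transform chosen according to the ratio of distance to time.
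\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Grigor'yan and Saloff-Coste \cite{GS} obtained matching heat kernel bounds on non-parabolic connected sums of finitely many Harnack manifolds. Dautenhahn and Saloff-Coste \cite{DS} added mixed boundary condition, by constructing one harmonic function whose $h$-transform removes the Dirichlet boundary. Related work allows parabolic sums \cite{GIS} or infinite gluing sets \cite{DS2}. In all these results the space consists of finitely many pieces, each of which satisfies the parabolic Harnack inequality at all scales, possibly after an $h$-transform.

This paper concerns the most natural manifolds with infinitely many ends. Take a compact piece with several openings, and glue copies of it in the pattern of a regular tree. For instance, take the universal cover of a disc with two holes, and impose Dirichlet condition above some boundary arcs and Neumann condition elsewhere. The result has a Cantor set of ends, each a narrow channel. Its volume grows exponentially and the bottom $\lambda_0$ of its spectrum is positive.

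The same features appear on the universal cover of a closed negatively curved manifold. In constant curvature, sharp bounds are due to Davies and Mandouvalos \cite{DM}. In variable curvature, Ledrappier and Lim \cite{LL} proved that $p(t,x,y)\sim C(x,y)t^{-3/2}e^{-\lambda_0t}$ for \emph{fixed} $x,y$, following the theorem of Gou\"ezel \cite{Go} for random walks on hyperbolic groups. To our knowledge, matching bounds in which $t$, $x$ and $y$ all vary were not known in either setting.

We obtain such bounds on every cover of a compact manifold with non-elementary hyperbolic deck group. No curvature assumption is made. Write $d=d(x,y)$ and
\[ \mathcal G_\lambda(x,y)=\int_0^\infty e^{\lambda t}p(t,x,y)\,dt,\qquad \lambda\le\lambda_0 .\]
Theorem \ref{main} shows that, for all $t\ge1$ and $d\ge1$,
\begin{equation}\label{intro1}
p(t,x,y)\approx \frac{d}{t^{3/2}}\,e^{-\lambda_0t}\,\mathcal G_{\lambda_0}(x,y)\exp\Big(-c\frac{d^2}{t}\Big).
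\end{equation}
As in \cite{GS,DS}, the sign $\approx$ means upper and lower bounds of this form with different constants, including $c$.

On these manifolds heat travels at linear speed. In the region $d\asymp t$ where most of it sits, changing $c$ costs a factor exponential in $t$. Our main estimate removes this loss. For every $K$, if $t\ge 1$ and $1\le d\le Kt$, then
\begin{equation}\label{intro2}
p(t,x,y)\asymp \frac{d}{t^{3/2}}\ \inf_{\lambda\le\lambda_0}\,e^{-\lambda t}\,\mathcal G_\lambda(x,y),
\end{equation}
where $\asymp$ means that \emph{the ratio of the two sides is bounded above and below}. So the elementary Chernoff bound, multiplied by one universal factor, gives the heat kernel up to a constant.

\subsection{Description of the Method}
A first $h$-transform, by a periodic ground state, removes the Dirichlet boundary as in \cite{GyS,DS}. We then make a second one, with $h=\mathcal G_\lambda(\cdot,y)$ and $\lambda=\lambda_0-\alpha$. The transformed process travels from $x$ to $y$, and its lifetime $T$ has density $e^{\lambda t}p(t,x,y)/\mathcal G_\lambda(x,y)$.

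The mean of $T$ is of order $d\alpha^{-1/2}$, and we show that its variance is at most of order $\sigma^2=d\alpha^{-3/2}$. When $d^2\gg t$ we choose $\alpha\asymp d^2/t^2$ so that the mean is $t$, and prove that the density of $T$ at $t$ is of order $1/\sigma\asymp d/t^{3/2}$. The difficulty is to do this uniformly as $\alpha\to0$, where $T$ is dominated by rare long excursions away from the geodesic. The remaining range $d^2\lesssim t$ follows from the semigroup property.

Section \ref{setup} states the hypotheses. Section \ref{green} studies the Green functions, and Section \ref{life} the lifetime. Section \ref{hk} proves the main theorem, and Section \ref{exs} gives examples. Appendix \ref{ancona} proves Ancona's inequality up to $\lambda_0$ in our setting. That appendix and Section \ref{green} adapt arguments of Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go}. Appendix \ref{earlier} says what is taken from earlier work and what remains open.

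\section{Set-up and notation}\label{setup}

\subsection{The manifold}
Let $M$ be a connected, metrically complete, weighted Riemannian manifold with boundary $\delta M$ (possibly empty), distance $d$ and measure $\mu$. As in \cite{DS}, the Dirichlet boundary is a closed set $\partial\Omega\subseteq\delta M$ that is a locally finite disjoint union of smooth hypersurfaces with boundary, and $\Omega=M\setminus\partial\Omega$. The heat kernel $p$ is that of the closure of $\int|\nabla f|^2d\mu$ on $\mathcal C_c^\infty(\Omega)$, and $\lambda_0$ is the bottom of the corresponding $L^2$ spectrum. We assume:
\begin{itemize}
\item[(H1)] A group $\Gamma$ acts freely, properly and cocompactly on $M$, by isometries that preserve $\mu$ and $\Omega$.
\item[(H2)] $\Gamma$ is Gromov hyperbolic and non-elementary (not virtually cyclic).
\end{itemize}
We fix a point $o\in M$.

\subsection{The periodic \texorpdfstring{$h$}{h}-transform}
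Let $h$ be the lift of the positive ground state of the mixed problem on $\Omega/\Gamma$, with eigenvalue $\lambda_*$. If $\partial\Omega=\emptyset$, then $h=1$ and $\lambda_*=0$. Put $\nu=h^2\mu$ and define $p_h$ and $q$ by
\begin{equation}\label{doob}
p(t,x,y)=e^{-\lambda_*t}h(x)h(y)\,p_h(t,x,y)=e^{-\lambda_0t}h(x)h(y)\,q(t,x,y).
\end{equation}
Then $p_h$ is the heat kernel of $\int|\nabla f|^2d\nu$.

The domain $\Omega/\Gamma$ is uniform in the compact manifold $M/\Gamma$. For such a domain, the ground state transform is a strictly local regular Dirichlet form on the completion $M/\Gamma$, with intrinsic distance $d$, and it satisfies volume doubling and the Poincar\'e inequality; see \cite[Section 7]{LS} and \cite[Chapter 5]{GyS}. These properties lift to $M$, up to any fixed scale. By \cite{St}, $p_h$ is the continuous transition density of a diffusion $X$ on $M$, and we have the following consequences.
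\begin{itemize}
\item[(C1)] The parabolic Harnack inequality holds up to any fixed scale, uniformly on $M$. For $t\le1$, $p_h\approx\nu(B(x,\sqrt t))^{-1}e^{-cd^2/t}$.
\item[(C2)] We have $q\ge c\,e^{-Ct-Cd^2/t}$ for $t>0$, and $q\le Ce^{Ct-cd^2/t}$ for $t\ge1$. The kernel killed outside $B(z,2)$ is at least $c$ at time $1$ on $\overline B(z,1)\times\overline B(z,1)$.
\item[(C3)] Balls of any fixed radius have $\nu$-measure bounded above and below. For $r\ge1$, $ce^{cr}\le\nu(B(x,r))\le Ce^{Cr}$ (by (H1) and (H2)).
\end{itemize}
From now on, integrals over $M$ and inner products refer to $\nu$.

The operators $Q_t$ with kernel $q$ are self-adjoint contractions, and $0$ is in the spectrum of their generator. Let $B_x=\overline B(x,1)$ and $\phi_x=\mathbf 1_{B_x}/\nu(B_x)$. For $\alpha\ge0$, set
\[
G_\alpha=\int_0^\infty e^{-\alpha t}Q_t\,dt,\qquad u_x=G_\alpha\phi_x,
\]
\[
\bar q(t,x,y)=\langle Q_t\phi_x,\phi_y\rangle,\qquad g_\alpha(x,y)=\langle u_x,\phi_y\rangle .
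\]
Thus $\mathcal G_{\lambda_0-\alpha}(x,y)=h(x)h(y)G_\alpha(x,y)$. We fix $A\ge1$ and consider $\alpha\le A$. Constants may depend on $A$ but not on $\alpha$, and we often write $g$ for $g_\alpha$.

By (C1) and (C2),
\begin{equation}\label{shift}
c\,\bar q(t-1,x,y)\le q(t,x,y)\le C\,\bar q(t+1,x,y),\qquad t\ge2 .
\end{equation}
Also $Q_t\phi_x(w)\le CQ_{t+1}\phi_x(w')$ for all $t>0$ when $d(w,w')\le1$. (For $t<1$, extend by zero to negative times if $w$ is far from $x$, and use (C2) otherwise.) Integration in $t$ gives
\begin{equation}\label{harn}
u_x(w)\asymp g(x,w),\qquad g(x,w)\le e^{C(1+d(w,w'))}g(x,w'),\qquad g(x,x)\ge c .
\end{equation}
In the same way, $G_\alpha(x,w)\asymp g(x,w)$ when $d(x,w)\ge1$. We use \eqref{harn} freely to move points by bounded distances.

For a closed set $F$ with entrance time $\tau$, let
\[ R_Ff(w)=\mathbb E_w\big[e^{(\lambda_0-\lambda_*-\alpha)\tau}f(X_\tau);\ \tau<\infty\big]. \]
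An open set as a superscript indicates killing outside that set. A function $V\ge 0$ as a superscript indicates killing at rate $V$. For $f\ge0$, the strong Markov property gives
\begin{equation}\label{markov}
G_\alpha f=G_\alpha^{M\setminus F}f+R_FG_\alpha f .
\end{equation}
So $R_FG_\alpha f\le G_\alpha f$, with equality if $f$ is supported in $F$.

\subsection{Hyperbolicity}
Write $(x|y)_z=\frac12\big(d(x,z)+d(z,y)-d(x,y)\big)$. Given a geodesic $\gamma:[0,\ell]\to M$ from $x$ to $y$, put
\[ b(w)=(w|y)_x\in[0,\ell],\qquad w^*=\gamma(b(w)). \]
The function $b$ is $1$-Lipschitz and $b(\gamma(s))=s$. Since $M$ is quasi-isometric to $\Gamma$, it is hyperbolic. Approximation of finite sets by trees \cite[Chapter 2]{GH} gives a constant $\delta_0$ with the following properties.
\begin{itemize}
\item[(T1)] $(w|\gamma(s))_{w^*}\le\delta_0$ for all $s$, and $(w|y)_{\gamma(s)}\le\delta_0$ if $b(w)\le s$.
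\item[(T2)] If $b(w)\le s\le b(w')$ and $b(w')-b(w)\ge\delta_0$, then $(w|w')_{\gamma(s)}\le\delta_0$.
\item[(T3)] Any three points have a center $z$ at which their pairwise products are at most $\delta_0$. The set of $z$ at which these products are at most a given constant has bounded diameter.
\item[(T4)] $d(z,\gamma)\le(x|y)_z+\delta_0$ and $(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-\delta_0$.
\end{itemize}

\begin{lem}\label{dir}
There are a finite set $\Sigma\subset\Gamma$ and a constant $C$ such that, for all $a_1,a_2,w\in M$, some $f\in\Sigma$ satisfies $(a_1|fw)_o\le C$ and $(a_2|fw)_o\le C$.
\end{lem}

\begin{proof}
Take high powers $f_1,\dots,f_4$ of independent loxodromic elements. We can arrange that the eight points $f_i^{\pm1}o$ have pairwise products at $o$ at most $D$, while $d(o,f_io)>2D+3\delta_0$. By (T4), each of $(w|f_i^{-1}o)_o$, $(a_1|f_io)_o$, $(a_2|f_io)_o$ exceeds $D+\delta_0$ for at most one $i$. Choose $i$ for which none does. Then
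\[ (f_iw|f_io)_o=d(o,f_io)-(w|f_i^{-1}o)_o>D+2\delta_0 ,\]
and (T4) gives $(a_j|f_iw)_o\le D+2\delta_0$.
\end{proof}

\section{Behavior of Green functions}\label{green}

Define the shell integrals
\[ S_n=S_n(\alpha)=\int_{n\le d(o,w)<n+1}g_\alpha(o,w)^2\,dw .\]
By \eqref{harn} and (C3), $S_{n+1}\le CS_n$. Lemma \ref{dir} says that boundedly many translates of a certain set cover $M$. With \eqref{harn} and cocompactness, it yields $C_0\ge\delta_0$ such that for all $z,a_1,a_2$ and $n$,
\begin{equation}\label{cone}
\int_{W\cap\{|d(z,w)-n|\le C_0\}}g(z,w)^2\,dw\ge cS_n,\qquad
W=\{w:(a_1|w)_z,\ (a_2|w)_z\le C_0\}.
\end{equation}

\begin{lem}\label{shell}
Uniformly in $\alpha\in[0,A]$, $n\ge 0$ and $x,y,z\in M$,
\[ g(x,y)\le C,\qquad g(x,y)\ge c\,g(x,z)g(z,y),\qquad S_{n+1}\asymp S_n\le C .\]
\end{lem}

\begin{proof}
By monotone convergence we may assume $\alpha>0$. Put $g_*=g(o,o)$. On $B_z$ we have $u_x\ge cg(x,z)$ and $u_z\le Cg_*$. Hence
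\[ u_x\ge R_{B_z}u_x\ge c\,g(x,z)R_{B_z}u_z/g_*=c\,g(x,z)u_z/g_* ,\]
that is,
\begin{equation}\label{super}
g_*\,g(x,y)\ge c\,g(x,z)g(z,y).
\end{equation}

\emph{Step 1 (Normalized shell integrals):} Let $\widehat S_n=S_n/g_*^2$. For $z$ in the $n$th shell, apply \eqref{cone} with $a_1=a_2=o$ and with $m$ in place of $n$. The points $w$ obtained satisfy $d(o,w)=n+m+O(1)$. By (T4), each of them comes from a set of $z$ of bounded measure. So \eqref{super} and $S_{j+1}\le CS_j$ give
\[ \widehat S_n\widehat S_m\le C\,\widehat S_{n+m-n_1}\qquad(n+m\ge n_1) \]
for a fixed integer $n_1$. Taking $m=n_1+1$ gives $S_n\le CS_{n+1}$.

The sequence $\widehat S_{n+n_1}/C$ is supermultiplicative. It is summable because $u_o\in L^2$. Hence its terms with $n\ge1$ are less than $1$, and $\widehat S_n\le C$ for all $n$.

\emph{Step 2 (A bound for $g_*$):} Let $y\in M$ and $V=\mathbf 1_{B_y}$. The identity $G_\alpha=G_\alpha^V+G_\alpha VG_\alpha^V$ gives
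\[ g_*\le\langle G_\alpha^V\phi_o,\phi_o\rangle+Cg(o,y)\int VG_\alpha^V\phi_o,
\qquad g(o,y)\ge cg_*\int VG^V_\alpha\phi_o .\]
Therefore
\[ g_*\le\langle G^V_\alpha\phi_o,\phi_o\rangle+C\big(g(o,y)/g_*\big)^2g_* .\]
Since $\widehat S_n\le C$ and volume grows exponentially, there is a radius $r$, independent of $\alpha$, and a point $y\in B(o,r)$ for which the last term is at most $g_*/2$.

The operator $(G^V_\alpha)^{-1}$ dominates $V$ in the sense of forms, so $\langle G_\alpha^V\phi_y,\phi_y\rangle\le1/\nu(B_y)$. Since $Q_1^V\phi_y\ge c_r\phi_o$, it follows that $\langle G^V_\alpha\phi_o,\phi_o\rangle\le C_r$. Thus $g_*\le C$. The Cauchy--Schwarz inequality then bounds $g(x,y)$, and the lemma follows.
\end{proof}

\begin{thm}\label{anc}
For every $\beta$, uniformly in $\alpha\in[0,A]$,
\[ g(x,y)\asymp g(x,z)g(z,y)\qquad\text{whenever }(x|y)_z\le\beta .\]
Moreover, $g(x,y)\le Ce^{-cd(x,y)}$.
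\end{thm}

The proof is in Appendix \ref{ancona}. For a geodesic $\gamma$ from $x$ to $y$ of length $\ell$, Theorem \ref{anc} and (T1) give
\begin{equation}\label{pi}
\pi(w):=\frac{u_x(w)u_y(w)}{g(x,y)}\asymp g(w^*,w)^2 .
\end{equation}

\begin{prop}\label{edge}
We have $S_n(0)\asymp1$. For $0<\alpha\le A$ and all $x,y,z$,
\begin{equation}\label{eta}
\int u_z^2\asymp\alpha^{-1/2},\qquad \langle G_\alpha u_z,u_z\rangle\asymp\alpha^{-3/2},
\end{equation}
\begin{equation}\label{mean}
-\partial_\alpha\log g_\alpha(x,y)=\int\pi\asymp(1+\ell)\alpha^{-1/2}.
\end{equation}
For $\alpha=0$, all $r\ge0$ and all sufficiently large $R$,
\begin{equation}\label{tube}
\int_{r\le d(w,\gamma)<r+1}\pi\le C(1+\ell),\qquad \int_{R\le d(w,\gamma)\le2R}\pi\ge c(1+\ell)R .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1 (Shell integrals at $\alpha=0$):} Theorem \ref{anc} gives $S_{n+m}\le CS_nS_m$. So either $S_n(0)\ge c$ for all $n$, or $S_n(0)\le Ce^{-2\varepsilon n}$ for some $\varepsilon>0$. Suppose the latter, and put $f(w)=g_0(o,w)e^{\varepsilon d(o,w)}$. Applying \eqref{pi} to a geodesic from $o$ to $x$,
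\[ \int g_0(x,w)f(w)\,dw\le Cg_0(o,x)\int g_0(w^*,w)^2e^{\varepsilon b(w)+\varepsilon d(w^*,w)}dw\le Cf(x), \]
where we integrate separately over each set $\{j\le b<j+1\}$. By Schur's test, the kernel $g_0$ is bounded on $L^2$. By \eqref{shift}, so is $G_0$. This is impossible, because $0$ is in the spectrum.

\emph{Step 2 (A differential inequality):} Let $\eta(\alpha)=\int u_o^2$. Step 1 shows that $\eta(0+)=\infty$. By \eqref{harn},
\[ -\eta'=2\langle G_\alpha u_o,u_o\rangle\asymp\iint g(o,w)g(w,v)g(v,o)\,dw\,dv .\]
If $z$ is within distance $1$ of a center of $o,w,v$, the integrand is comparable to $g(o,z)^2g(z,w)^2g(z,v)^2$. Integrating over $z$ as well gives $-\eta'\le C\eta^3$.

Conversely, given $z$, restrict to those $w$ with $(o|w)_z\le C_0$, and then to those $v$ with $(o|v)_z,(w|v)_z\le C_0$. By \eqref{cone}, each restriction keeps a fixed fraction of $\eta$. By (T3), each pair $(w,v)$ comes from a set of $z$ of bounded measure. Hence $-\eta'\ge c\eta^3$. So $(\eta^{-2})'\asymp1$, which proves \eqref{eta}.

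\emph{Step 3 (Integrals of $\pi$):} By \eqref{pi}, the set $\{j\le b<j+1\}$ contributes at most $C\eta$ to $\int\pi$. When $\alpha=0$, it contributes at most $C$ to the first integral in \eqref{tube}, since $d(w,\gamma)=d(w,w^*)+O(1)$.

For the lower bounds use \eqref{cone} with $z=\gamma(j)$, $a_1=x$ and $a_2=y$, for each integer $j\le\ell$. On the corresponding set $W$ we have $|b(w)-j|=|(y|w)_z-(x|w)_z|\le C_0$. These sets therefore have bounded overlap, and $\pi(w)\asymp g(z,w)^2$ on each. Summing over $j$ and over the shells finishes the proof.
\end{proof}

Integrating \eqref{mean} gives
\begin{equation}\label{sqrt}
e^{-C(1+\ell)\sqrt\alpha}\le g_\alpha(x,y)/g_0(x,y)\le e^{-c(1+\ell)\sqrt\alpha},\qquad 0\le\alpha\le A .
\end{equation}

\section{The lifetime of the transformed process}\label{life}

Fix $x,y$ with $\ell=d(x,y)\ge1$, a geodesic $\gamma$ from $x$ to $y$, and $\alpha\in(0,A]$. Let $T$ be a random variable with density
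\[ f_\alpha(t)=e^{-\alpha t}\,\bar q(t,x,y)/g_\alpha(x,y). \]
It is the lifetime of the $u_y$-transformed process started near $x$.

\begin{thm}\label{T}
Let $\sigma^2=\ell\alpha^{-3/2}$. Then $\mathbb ET\asymp\ell\alpha^{-1/2}$ and $\operatorname{Var}T\le C\sigma^2$. If $\ell\sqrt\alpha\ge1$, then also $\sup f_\alpha\le C/\sigma$.
\end{thm}

The estimate of the mean is \eqref{mean}. The other two estimates rest on the next lemma. It says that the process has a definite chance of visiting a given ball on $\gamma$ before going much further, and that it can make long excursions from that ball.

\subsection{Passing through a ball}
Given $L\le s\le\ell-1$, put
\[ z=\gamma(s-L),\qquad H=\{b<s\},\qquad F=B_z\cup\{b\ge s\}. \]

\begin{lem}\label{gate}
There is $L\ge\delta_0+3$, independent of $x,y,s$ and $\alpha$, such that
\begin{gather}
R_F(\mathbf 1_{B_z}u_y)\ge c\,u_y\quad\text{on }\{b\le s-L\},\label{doeb}\\
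a(t):=\langle Q^H_t\phi_z,\phi_z\rangle\ge c\,t^{-3/2}\quad\text{for }t\ge1.\label{loops}
\end{gather}
\end{lem}

\begin{proof}
If $b(v)\ge s$, then Theorem \ref{anc} gives
\[ u_z(v)u_y(z)\le Cg(z,v^*)^2g(v,v^*)g(v^*,y)\le Ce^{-cL}u_y(v). \]
Now let $(w|y)_z\le C_0$. Applying $R_{M\setminus H}$ to this inequality, and using Theorem \ref{anc} again,
\[ R_{M\setminus H}u_z(w)\le Ce^{-cL}u_y(w)/u_y(z)\le Ce^{-cL}u_z(w). \]
The constants do not depend on $L$. For $L$ large, \eqref{markov} thus yields
\begin{equation}\label{half}
G_\alpha^H\phi_z(w)\ge\tfrac12u_z(w)\qquad\text{whenever }(w|y)_z\le C_0,\quad 0<\alpha\le A.
\end{equation}
By (T1), this applies when $b(w)\le s-L$. The function $G^H_\alpha\phi_z$ is bounded, vanishes off $H$, and is fixed by $R_F$. So it is at most $CR_F\mathbf 1_{B_z}$, and
\[ R_F(\mathbf 1_{B_z}u_y)(w)\ge c\,u_y(z)u_z(w)\ge c\,u_y(w). \]
This is \eqref{doeb}.

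By \eqref{half}, \eqref{cone} and \eqref{eta},
\[ \int_0^\infty te^{-\alpha t}a(t)\,dt=\|G^H_\alpha\phi_z\|_2^2\asymp\alpha^{-1/2}\qquad\text{for all }\alpha\in(0,A]. \]
The function $a$ is non-increasing by the spectral theorem. Taking $\alpha=1/t$ gives $a(t)\le Ct^{-3/2}$. So, for a small fixed $\theta$, the times $t\le\theta/\alpha$ contribute at most half of the integral. The remaining times contribute at most $a(\theta/\alpha)\alpha^{-2}$. This proves \eqref{loops}.
\end{proof}

\subsection{The variance}

\begin{proof}[Proof of the variance bound in Theorem \ref{T}]
We have $\mathbb ET=\int\pi$ and $\mathbb ET^2=2\iint\pi(w,v)\,dw\,dv$, where
\[ \pi(w,v)=u_x(w)G_\alpha(w,v)u_y(v)/g(x,y). \]
We split the double integral into three parts.

\emph{Part 1 ($b(v)\ge b(w)+2L$):} Let $f=G_\alpha(\cdot,v)/u_y$ and $s_0=b(v)-L$. By (T2) and Theorem \ref{anc}, $f\asymp f(\gamma(s_0))$ on $\{b\le s_0\}$.

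Let $L\le s\le s_0$. Both $G_\alpha(\cdot,v)$ and $u_y$ are fixed by $R_F$. So, at a point of $\{b\le s-L\}$, the value of $f$ is an average of its values on $B_z\cup\{b=s\}$. By \eqref{doeb}, this average gives weight at least $c$ to $B_z$.

Let $f_-$ and $f_+$ be the infimum and supremum of $f$ on $\{b\le s\}$. The functions $(f-f_-)u_y$ and $(f_+-f)u_y$ are non-negative solutions of the same elliptic equation as $u_y$ in $B(z,L)$. By the Harnack inequality,
\[ f-f_-\ge c\,(f(z)-f_-),\qquad f_+-f\ge c\,(f_+-f(z))\qquad\text{on }\{b\le s-L\}. \]
Hence the oscillation of $f$ on $\{b\le s-L\}$ is at most $(1-c)(f_+-f_-)$.

Now $\pi(w,v)/(\pi(w)\pi(v))$ equals $f(w)$ divided by $u_x(v)/g(x,y)$. The latter is an average of $f$ over $B_x\subset\{b\le1\}$. Iterating the oscillation bound gives
\[ \pi(w,v)\le\pi(w)\pi(v)\big(1+Ce^{-c(b(v)-b(w))}\big). \]

\emph{Part 2 ($b(v)\le b(w)-2L$):} Factor the four Green functions in $\pi(w,v)$ at $v^*$ and $w^*$, using Theorem \ref{anc}. This gives
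\[ \pi(w,v)\le C\pi(w)\pi(v)\,g(v^*,w^*)^2\le C\pi(w)\pi(v)\,e^{-c(b(w)-b(v))}. \]

\emph{Part 3 ($|b(v)-b(w)|<2L$):} If $j\le b(w)<j+1$, then
\[ \pi(w,v)\le Cu_{\gamma(j)}(w)\,G_\alpha(w,v)\,u_{\gamma(j)}(v). \]
By \eqref{eta}, these pairs contribute at most $C\alpha^{-3/2}$ for each $j$.

The main term of Part 1 contributes at most $(\mathbb ET)^2$ to $\mathbb ET^2$. Each set $\{j\le b<j+1\}$ has $\pi$-mass at most $C\alpha^{-1/2}$. Therefore
\[ \mathbb ET^2\le(\mathbb ET)^2+C\ell\alpha^{-1}+C\ell\alpha^{-3/2}\le(\mathbb ET)^2+C\sigma^2. \qedhere\]
\end{proof}

\subsection{The density}

\begin{proof}[Proof of the density bound in Theorem \ref{T}]
For $0<|\xi|\le1$, put
\[ \psi=\psi(\xi)=\min\{\xi^2\alpha^{-3/2},\,|\xi|^{1/2}\}. \]
We will show that $|\mathbb Ee^{-i\xi T}|\le Ce^{-c\ell\psi}$. Let $\tilde u=G_{\alpha+i\xi}\phi_y$ and
\[ m(s)=\sup_{\{b\le s\}}|\tilde u|/u_y\le1 .\]
Fix $L\le s\le\ell-1$.

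\emph{Step 1 (Excursions from $B_z$ cause cancellation):} Write $\hat a(\zeta)=\int_0^\infty e^{-\zeta t}a(t)\,dt$. Then
\[ \hat a(\alpha)^2-|\hat a(\alpha+i\xi)|^2=\iint\big(1-\cos\xi(t-t')\big)e^{-\alpha(t+t')}a(t)a(t')\,dt\,dt' .\]
Let $t_0=1/\max\{\alpha/A,|\xi|\}\ge1$, and keep only $t'\in[1,2]$ and $t\in[3t_0,4t_0]$. There $|\xi|t_0\le|\xi|(t-t')\le4$. By \eqref{loops}, the integral is at least $c\,\xi^2t_0^{3/2}\ge c\psi$. Since $\hat a(\alpha)\le C$, we get $\hat a(\alpha)-|\hat a(\alpha+i\xi)|\ge c\psi$.

For $w,w'\in B_z$, (C2) gives $q^H(t+2,w,w')\ge c\,a(t)$. Split $q^H$ into this minorant and a non-negative remainder. For $w\ne w'$ we find
\begin{equation}\label{defect}
|G^H_{\alpha+i\xi}(w,w')|\le G^H_\alpha(w,w')-c\psi .
\end{equation}

\emph{Step 2 (Contraction on $B_z$):} Let $V=\mathbf 1_{B_z}$ and let $\tau$ be the exit time from $H$. Define
\[ \tilde v(w)=\mathbb E_w\Big[e^{(\lambda_0-\lambda_*-\alpha-i\xi)\tau-\int_0^\tau V(X_r)dr}\,\tilde u(X_\tau);\ \tau<\infty\Big], \]
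and let $v$ be the same expression with $\xi=0$ and with $u_y$ in place of $\tilde u$. Then $|\tilde v|\le m(s)v$ in $H$. The identity
\[ 1=e^{-\int_0^\tau V(X_r)dr}+\int_0^\tau V(X_t)\,e^{-\int_t^\tau V(X_r)dr}\,dt \]
and the Markov property give, in $H$,
\[ u_y=v+G^H_\alpha(Vv),\qquad \tilde u=\tilde v+G^H_{\alpha+i\xi}(V\tilde v). \]
Integrate the first equation over $B_z$. Since $G^H_\alpha V\le C$, this gives $u_y(z)\le C\int Vv$. With \eqref{defect}, we obtain
\[ |\tilde u|\le m(s)\Big(u_y-c\psi\int Vv\Big)\le(1-c\psi)\,m(s)\,u_y\qquad\text{on }B_z .\]

\emph{Step 3 (Iteration):} We have $|\tilde u|\le R_F|\tilde u|$ and $u_y=R_Fu_y$. So Step 2 and \eqref{doeb} give $m(s-L)\le(1-c\psi)m(s)$. Start from $s=\ell-1$ and iterate. As $B_x\subset\{b\le1\}$,
\[ |\mathbb Ee^{-i\xi T}|=|\langle\tilde u,\phi_x\rangle|/g(x,y)\le m(1)\le Ce^{-c\ell\psi}. \]

\emph{Step 4 (Inversion):} By (C2), $Q_r\phi_x\ge c\phi_x$ for $r\in[1,2]$. Hence $f_\alpha(t)\le C\,\mathbb P(t+1\le T\le t+2)$. Esseen's inequality \cite[Chapter III]{Pe} bounds the probability of any unit interval by $C\int_{-1}^1|\mathbb Ee^{-i\xi T}|\,d\xi$. Thus
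\[ f_\alpha(t)\le C\int_0^\infty\big(e^{-c\sigma^2\xi^2}+e^{-c\ell\sqrt\xi}\big)d\xi\le\frac C\sigma+\frac C{\ell^2}. \]
Finally, $\sigma\le\ell^2$ when $\ell\sqrt\alpha\ge1$.
\end{proof}

\section{Heat kernel estimates}\label{hk}

\begin{thm}\label{main}
Assume (H1) and (H2). Then $\mathcal G_{\lambda_0}$ is finite off the diagonal. Moreover, the following hold for all $t\ge1$ and $x,y\in\Omega$, with $d=d(x,y)$.
\begin{enumerate}[(a)]
\item If $d\ge1$, then
\[ p(t,x,y)\approx\frac d{t^{3/2}}\,e^{-\lambda_0t}\,\mathcal G_{\lambda_0}(x,y)\exp\Big(-c\frac{d^2}t\Big). \]
\item If $1\le d\le Kt$, then, with constants depending also on $K$,
\[ p(t,x,y)\asymp\frac d{t^{3/2}}\ \inf_{\lambda\le\lambda_0}e^{-\lambda t}\,\mathcal G_\lambda(x,y). \]
\item If $d\le1$, then $p(t,x,y)\asymp h(x)h(y)\,t^{-3/2}e^{-\lambda_0t}$.
\end{enumerate}
\end{thm}

Times $t\le1$ are covered by (C1) and \eqref{doob}. For the lower bound we need a form of the classical local limit theorem for densities (see \cite[Chapter VII]{Pe}).

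\begin{lem}\label{clt}
For every $B\ge1$ there are $k\ge2$ and $c>0$ with the following property. If $Y_1,\dots,Y_k$ are independent and centered, with $|Y_i|\le B$ and densities at most $B$, then the continuous density of $\sum Y_i$ is at least $c$ at $0$.
\end{lem}

\begin{proof}
The variances lie in $[1/(12B^2),B^2]$. The characteristic functions satisfy $|\varphi_i(\xi)|\le\exp(-c_B\min\{\xi^2,1\})$ and $\int|\varphi_i|^2\le2\pi B$. Near $0$, $\log\varphi_i(\xi)=-\frac12\xi^2\operatorname{Var}Y_i+O_B(|\xi|^3)$. By Fourier inversion, the density at $0$ multiplied by $(2\pi\sum\operatorname{Var}Y_i)^{1/2}$ tends to $1$ as $k\to\infty$, uniformly over all such families.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Finiteness follows from Lemma \ref{shell}. By \eqref{doob}, it is enough to estimate $q$. Write $\ell=d(x,y)$. We may assume that $K$ is large.

\emph{Step 1 (Choice of $A$):} Let $\alpha\ge1$ and $\ell\ge1$. Integrating the lower bound in (C2) over $t\in[\ell/\sqrt\alpha,2\ell/\sqrt\alpha]$ gives $g_\alpha(x,y)\ge e^{-C\ell\sqrt\alpha}$. Also $g_0\le C$, and $\log g_\alpha$ is convex in $\alpha$. Therefore
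\begin{equation}\label{fast}
-\partial_\alpha\log g_\alpha(x,y)\le\alpha^{-1}\log\frac{g_0(x,y)}{g_\alpha(x,y)}\le\frac{C_*\ell}{\sqrt\alpha},
\end{equation}
with $C_*$ independent of $A$. The same holds for $G_\alpha(x,y)$.

Fix $A\ge1$ with $C_*/\sqrt A\le1/(4K)$. If $1\le\ell\le Kt$, then $e^{\alpha t}G_\alpha(x,y)$ is increasing for $\alpha\ge A$. So (b) is equivalent to
\begin{equation}\label{goal}
q(t,x,y)\asymp\frac\ell{t^{3/2}}\,E,\qquad E=\min_{0\le\alpha\le A}e^{\alpha t}g_\alpha(x,y).
\end{equation}
By \eqref{sqrt}, in this range,
\begin{equation}\label{E}
g_0(x,y)\,e^{-C\ell^2/t}\le E\le g_0(x,y)\,e^{-c\ell^2/t}.
\end{equation}
In Steps 2 and 3 we assume $\ell\le Kt$ and $\ell^2\ge K_0t$, where $K_0$ is a large constant chosen last. These conditions force $\ell\ge K_0/K$ and $t\ge K_0/K^2$.

\emph{Step 2 (Upper bound in \eqref{goal}):} The mean $\mathbb ET$ tends to infinity as $\alpha\to0$, and is less than $t$ at $\alpha=A$. So at the minimizing $\alpha$ we have $\mathbb ET=t$. By Theorem \ref{T}, $\alpha\asymp\ell^2/t^2$. Hence $\ell\sqrt\alpha\ge1$ and $\sigma\asymp t^{3/2}/\ell$. By \eqref{shift} and the density bound, $q(t,x,y)\le CE/\sigma$.

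\emph{Step 3 (Lower bound in \eqref{goal}):} Cut $\gamma$ into $k$ equal parts at $x=x_0,x_1,\dots,x_k=y$, with $k$ chosen below. Put
\[ V_i=\mathbf 1_{B_{x_i}},\qquad \kappa_i(s)=\langle Q_s^{V_i}\phi_{x_{i-1}},\phi_{x_i}\rangle\le\bar q(s,x_{i-1},x_i). \]
Duhamel's formula and (C2) give
\[ \bar q(t,x_{i-1},y)\ge\int_0^t\langle V_iQ^{V_i}_s\phi_{x_{i-1}},Q_{t-s}\phi_y\rangle\,ds\ge c\int_0^{t-1}\kappa_i(s)\,\bar q(t-1-s,x_i,y)\,ds. \]
Iterating, and using \eqref{shift}, we get
\begin{equation}\label{conv}
q(t,x,y)\ge c^k(\kappa_1*\dots*\kappa_k)(t-k).
\end{equation}
The identity $G_\alpha=G_\alpha^{V_i}+G_\alpha V_iG_\alpha^{V_i}$ and the bound $u_{x_i}\le C$ show that
\begin{equation}\label{mass}
\int_0^\infty e^{-\alpha s}\kappa_i(s)\,ds\ge c_1\,g_\alpha(x_{i-1},x_i).
\end{equation}

Let $m_i(\alpha)$ be the mean lifetime for the pair $x_{i-1},x_i$, and let $\sigma_1^2=(\ell/k)\alpha^{-3/2}$. Suppose that $\ell/k\ge1$ and $(\ell/k)\sqrt\alpha\ge1$. By Theorem \ref{T} and Chebyshev's inequality, there is $K_1$ such that the interval
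\[ I_i=[m_i-K_1\sigma_1,\ m_i+K_1\sigma_1] \]
carries at least half of the mass in \eqref{mass}. Let $T_i$ be independent variables with densities proportional to $e^{-\alpha s}\kappa_i(s)\mathbf 1_{I_i}(s)$. By Theorem \ref{T} and \eqref{mass}, these densities are at most $C/\sigma_1$. So the variables $(T_i-\mathbb ET_i)/\sigma_1$ satisfy the hypotheses of Lemma \ref{clt}, with $B$ independent of $k$ and $\alpha$. We now fix $k$ as in that lemma.

Since $\sigma_1/m_i\asymp((\ell/k)\sqrt\alpha)^{-1/2}$, there is $K_2\ge1$ such that $K_1\sigma_1\le m_i/2$ whenever $\alpha\ge\alpha_1:=(K_2k/\ell)^2$. For $K_0$ large, we have $\alpha_1<A$, $\ell\ge k$ and $t\ge2k$. On $[\alpha_1,A]$, the function $\sum\mathbb ET_i$ is continuous in $\alpha$ and lies between $\frac12\sum m_i$ and $\frac32\sum m_i$. At $\alpha=A$ it is at most $3t/8$, by \eqref{fast}. At $\alpha=\alpha_1$ it is at least $c\ell^2/(K_2k)$, which exceeds $t$ for $K_0$ large.

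So we can choose $\alpha$ with $\sum\mathbb ET_i=t-k$, and then $\alpha\asymp\ell^2/t^2$. By \eqref{conv}, \eqref{mass}, Lemma \ref{clt} and Theorem \ref{anc},
\[ q(t,x,y)\ge\frac c{\sigma_1}\,e^{\alpha(t-k)}\prod_{i=1}^kg_\alpha(x_{i-1},x_i)\ge c\,\frac\ell{t^{3/2}}\,e^{\alpha t}g_\alpha(x,y)\ge c\,\frac{\ell}{t^{3/2}}\,E. \]

\emph{Step 4 (Gaussian form away from the diagonal):} Let $\Psi(t,x,y)=q(t,x,y)/g_0(x,y)$. We claim that
\begin{equation}\label{far}
\Psi(t,x,y)\approx\ell\,t^{-3/2}e^{-c\ell^2/t}\qquad\text{if }t\ge1\text{ and }\ell^2\ge K_0t .
\end{equation}
For $\ell\le Kt$, this follows from Steps 2 and 3 and \eqref{E}. For $\ell\ge Kt$, it follows from (C2) and $e^{-C\ell}\le g_0\le C$. Indeed, both $t$ and $\ell$ are then at most $\ell^2/(Kt)$, and $K$ is large.

For any fixed $\theta>0$, the upper bound in \eqref{far} extends to $\ell\ge\max\{1,\theta\sqrt t\}$, with a constant $C_\theta$. To see this when $\ell^2\le K_0t$, apply the density bound of Theorem \ref{T} with $\alpha=\ell^{-2}$.

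\emph{Step 5 (The diffusive range):} It remains to prove that
\begin{equation}\label{near}
\Psi(t,x,y)\asymp(1+\ell)\,t^{-3/2}\qquad\text{if }t\ge1\text{ and }\ell^2\le K_0t .
\end{equation}
For bounded $t$ this follows from (C2). For $0<s<t$, with $\pi$ taken at $\alpha=0$, the semigroup property reads
\begin{equation}\label{sg}
\Psi(t,x,y)\asymp\int\Psi(s,x,w)\,\Psi(t-s,w,y)\,\pi(w)\,dw .
\end{equation}

For the lower bound, take $s=t/2$ and $R=\sqrt{K_0t}$. Keep only those $w$ with $R\le d(w,\gamma)\le2R$. By \eqref{far}, both factors $\Psi$ are at least $c/t$ there. By \eqref{tube}, this set has $\pi$-mass at least $c(1+\ell)\sqrt t$. The lower bound in \eqref{near} follows.

For the upper bound, first note that \eqref{shift} and \eqref{sqrt} give, for $r\ge2$,
\begin{equation}\label{tail}
\int_r^\infty\Psi(s,x,y)\,ds\le C\Big(1-\frac{g_{1/r}(x,y)}{g_0(x,y)}\Big)\le C\,\frac{1+\ell}{\sqrt r}.
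\end{equation}
Fix $t_1$. Let $N$ be the supremum of $t^{3/2}\Psi(t,x,y)/(1+d(x,y))$ over all $x,y$ and all $t\in[1,t_1]$. It is finite by (C2) and Step 4.

Let $\theta>0$ be small. If $t\le\theta^{-2}$ or $\ell\ge\theta\sqrt t$, the ratio is at most $C_\theta$. Otherwise, average \eqref{sg} over $s\in[t/3,2t/3]$ and split the integral in two.

Where $d(w,\gamma)\le\theta\sqrt t$, both $d(x,w)$ and $d(w,y)$ are at most $2\theta\sqrt t$. So $\Psi(t-s,w,y)\le CN\theta/t$. By \eqref{tail}, the average of $\Psi(s,x,w)$ over $s$ is at most $C\theta/t$. By \eqref{tube}, the $\pi$-mass of this region is at most $C(1+\ell)\theta\sqrt t$. Its contribution is therefore at most $C\theta^3N(1+\ell)t^{-3/2}$.

Where $d(w,\gamma)>\theta\sqrt t$, Step 4 bounds both factors $\Psi$ by $C_\theta\,t^{-1}e^{-c\,d(w,\gamma)^2/t}$. By \eqref{tube}, this region contributes at most $C_\theta(1+\ell)t^{-3/2}$.

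Thus $N\le C\theta^3N+C_\theta$, with $C$ independent of $\theta$ and $t_1$. Choosing $\theta$ small bounds $N$ independently of $t_1$, and proves \eqref{near}.

Estimates \eqref{far} and \eqref{near} give (a) and (c). In the range of \eqref{near}, estimate \eqref{E} gives $E\asymp g_0(x,y)$. So \eqref{goal} holds there too, and (b) follows.
\end{proof}

\begin{rem}
After Section \ref{setup}, the smooth structure of $M$ is never used. We need only a geodesic metric, a proper cocompact action, and an invariant symmetric diffusion satisfying (C1)--(C3). So the theorem also holds for Brownian motion on a Cayley graph, viewed as a metric graph, of any non-elementary hyperbolic group.
\end{rem}

\section{Examples}\label{exs}

\begin{example}
Let $M$ be the universal cover of a disc with two holes, with Dirichlet condition above finitely many closed boundary arcs. The deck group is free of rank two, so Theorem \ref{main} applies. In particular, $p(t,o,o)\asymp t^{-3/2}e^{-\lambda_0t}$ for $o\in\Omega$ and $t\ge1$.

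With only one hole, $M$ is a periodic strip and $\Gamma=\mathbb Z$. Then $(M,\nu)$ is a Harnack manifold of linear growth, and $p(t,o,o)\asymp t^{-1/2}e^{-\lambda_0t}$. So elementary groups must be excluded in (H2).
\end{example}

\begin{example}
Let $N_1,\dots,N_k$ be compact manifolds of the same dimension $n\ge3$, with hyperbolic fundamental groups. Finite and infinite cyclic groups are allowed. The fundamental group of $N_1\#\cdots\#N_k$ is their free product, which is hyperbolic. If at least two factors are non-trivial, the universal cover is a connected sum of infinitely many copies of the covers $\widetilde N_i$. Unless the free product is virtually cyclic, Theorem \ref{main} applies to it. This holds for any metric, weight and mixed boundary condition lifted from the compact manifold.
\end{example}

\begin{example}
The theorem applies to the universal cover of any closed manifold of negative sectional curvature. It also applies after removing a periodic family of disjoint small balls, with Dirichlet or Neumann condition on their boundaries.

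On $\mathbb H^3$ we have $\lambda_0=1$ and $\mathcal G_\lambda=e^{-d\sqrt{1-\lambda}}/(4\pi\sinh d)$. In this case \eqref{intro2} is an identity:
\[ p(t,x,y)=\frac1{(4\pi t)^{3/2}}\frac d{\sinh d}\,e^{-t-d^2/4t}=\frac1{\sqrt{4\pi}}\,\frac d{t^{3/2}}\ \inf_{\lambda\le1}e^{-\lambda t}\mathcal G_\lambda(x,y). \]
\end{example}

\begin{example}
Some consequences do not involve the Green function at all. Assume (H1) and (H2), and let $t\ge1$. The midpoint of the Brownian loop of duration $2t$ based at $x$ has density $q(t,x,\cdot)^2/q(2t,x,x)$ with respect to $\nu$. By \eqref{far}, \eqref{near} and $S_n(0)\asymp1$, the probability that its distance from $x$ lies in $[n,n+1)$ is
\[ \approx(1+n)^2\,t^{-3/2}e^{-cn^2/t}. \]
This is the profile of a three-dimensional Bessel bridge, which was found for hyperbolic spaces and homogeneous trees in \cite{BJ}.

Likewise, the exponential decay of $g_0$ and the bound $S_n(0)\le C$ give
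\[ \|p(t,x,\cdot)\|_{L^r(\mu)}\asymp h(x)\,t^{-3/2}e^{-\lambda_0t}\qquad\text{for each }r\in(2,\infty]. \]
\end{example}

\appendix

\section{Ancona's inequality up to the bottom of the spectrum}\label{ancona}

We prove Theorem \ref{anc} by adapting the random barrier argument of \cite{Go} and the induction of \cite{GL}. From Section \ref{green} we use only Lemma \ref{shell}.

Given $z$, write $|w|=d(z,w)$. For a small fixed $\varepsilon>0$, the chain construction of \cite[Chapter 7]{GH} gives a symmetric Borel function $\varrho$ on $M\times M$ that satisfies the triangle inequality and
\[ \tfrac12e^{-\varepsilon(w|w')_z}\le\varrho(w,w')\le e^{-\varepsilon(w|w')_z}. \]

\begin{lem}\label{avoid}
For every $\beta$ there are $c,D_0>0$ with the following property. If $(x|y)_z\le\beta$, $D\ge D_0$ and $|x|,|y|\ge2D$, then $U=M\setminus\overline B(z,D)$ satisfies
\[ G_0^U(x,y)\le\exp(-e^{cD}). \]
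\end{lem}

\begin{proof}
Here $\alpha=0$. By the Harnack inequality in $U$, it is enough to bound $G_0^U\phi_y(x)$.

\emph{Step 1 (Barriers):} Let $\theta=\frac12e^{-\varepsilon\beta}\le\varrho(x,y)$, and let $N=\lfloor e^{c_2D}\rfloor$ with $c_2<\varepsilon$ small. For $1\le i\le N$, choose $s_i$ in the interval $[2i\theta/8N,\,(2i+1)\theta/8N]$. Let $F_i$ be the closure of
\[ \{w:\ |w|\ge D,\ |\varrho(x,w)-s_i|\le e^{-\varepsilon|w|}\}. \]
When $d(w,w')\le2$, we have $|\varrho(x,w)-\varrho(x,w')|\le e^{-\varepsilon(|w|-d(w,w'))}$. For large $D$, $\varrho(x,\cdot)<s_1$ near $x$ and $\varrho(x,\cdot)>s_N$ on $B_y$. So a continuous path in $U$ from $x$ to $B_y$ visits $F_1,\dots,F_N$ in this order. The unit neighborhood of $F_i$ lies in
\[ F_i^+=\{w:\ |w|\ge D-2,\ |\varrho(x,w)-s_i|\le Ce^{-\varepsilon|w|}\}. \]

Suppose $\Phi\ge0$ varies by a bounded factor on unit balls. The potential $\int_{F_i^+}u_v\,\Phi(v)\,dv$ dominates $c\Phi$ on $F_i$, so
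\[ R_{F_i}\Phi\le C\int_{F_i^+}g(\cdot,v)\Phi(v)\,dv .\]
The right side again satisfies \eqref{harn}. Apply this at each barrier, and then use the Cauchy--Schwarz inequality:
\begin{equation}\label{HS}
G^U_0\phi_y(x)\le R_{F_1}\cdots R_{F_N}u_y(x)\le\prod_{i=0}^N\big(CJ_i^{1/2}\big).
\end{equation}
Here $J_0=\int_{F_1^+}g(x,\cdot)^2$, $J_N=\int_{F_N^+}g(\cdot,y)^2$, and $J_i=\int_{F_i^+}\int_{F_{i+1}^+}g^2$ for $0<i<N$.

\emph{Step 2 (Random choice):} Take the $s_i$ independent and uniform in their intervals. Then $\mathbb P(w\in F_i^+)\le CNe^{-\varepsilon|w|}$. Consider two points in consecutive members of the list $\{x\},F_1^+,\dots,F_N^+,\{y\}$. For large $D$, they are at $\varrho$-distance at least $\theta/16N$. So their product at $z$ is at most $r=\varepsilon^{-1}\log(16N/\theta)$. For $0<i<N$, it follows that
\[ \mathbb EJ_i\le CN^2e^{-\varepsilon D}\iint_{(w|w')_z\le r}e^{-\varepsilon d(w,w')/2}g(w,w')^2\,dw\,dw' .\]
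Use $\Gamma$-invariance to move $w$ into a bounded fundamental domain. By (T4), at most $C(1+d(w,w'))e^{Cr}$ elements $f\in\Gamma$ satisfy $(w|w')_{fz}\le r$. Since $S_n\le C$, we get $\mathbb EJ_i\le CN^Ce^{-\varepsilon D}$.

The points $w$ with $n\le|w|<n+1$ and $(x|w)_z\le r$ lie in at most $2r+3$ unit shells about $x$. So $\mathbb EJ_0\le CN(1+r)e^{-\varepsilon D}$, and the same holds for $J_N$.

If $c_2$ is small, then $\mathbb E\sum J_i\to0$ as $D\to\infty$. For large $D$, some choice of the $s_i$ therefore makes every factor in \eqref{HS} at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anc}]
The lower bound is part of Lemma \ref{shell}. For the upper bound we may assume $d(x,y)\ge1$. We must bound
\[ \mathcal R(x,y)=\frac{G_\alpha(x,y)}{u_z(x)u_z(y)} \]
when $\varrho(x,y)\ge\theta=\frac12e^{-\varepsilon\beta}$.

Consider any pair with $\varrho(x,y)\ge\theta/2$ and $n=|x|\ge|y|$, where $n\ge n_0$ and $n_0$ is large. Let $z'$ be the midpoint of a geodesic from $z$ to $x$, and put $F=\overline B(z',n/10)$. Then $(x|y)_{z'}\le(x|y)_z\le C$ and $d(z',y)\ge n/2-C$. So Lemma \ref{avoid} applies at $z'$, with $D=n/10$. By \eqref{markov} and $R_Fu_z\le u_z$,
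\[ G_\alpha(x,y)\le\exp(-e^{cn})+\Big(\max_{w\in F}\mathcal R(w,y)\Big)u_z(x)u_z(y). \]
By \eqref{harn}, $u_z(x)u_z(y)\ge e^{-Cn}$. Hence some $w\in F$ satisfies
\[ \mathcal R(x,y)\le\mathcal R(w,y)+e^{-n}. \]
This point has $|w|\le0.6n$, $\varrho(x,w)\le e^{-0.4\varepsilon n}$ and $d(w,y)\ge1$.

The function $\mathcal R$ is symmetric. Repeat the step, always replacing the point farther from $z$, until both points lie in $B(z,n_0)$. The values of $n$ used on each side decrease geometrically and are at least $n_0$. For $n_0$ large, the total change in $\varrho$ is therefore at most $\theta/2$, so every step is legitimate. The errors $e^{-n}$ have bounded sum. For the final pair, $\mathcal R\le C$ by \eqref{harn} and Lemma \ref{shell}.

It remains to prove exponential decay. For $f\in\Gamma$, we have $\bar q(t,o,fo)\le\bar q(t,o,o)$, and the right side is integrable in $t$. The left side tends to $0$ as $f$ leaves finite sets, because $Q_t\phi_o\in L^2$. By dominated convergence, $g_0(x,y)\to0$ as $d(x,y)\to\infty$. Cutting a geodesic into pieces of a large fixed length, and using the upper bound just proved, gives $g\le g_0\le Ce^{-cd}$.
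\end{proof}

\section{Connection with earlier results}\label{earlier}

Bounds with no loss in the exponent are known on hyperbolic space \cite{DM} and on non-compact symmetric spaces \cite{AJ,AO}. They are also known on a class of asymptotically hyperbolic manifolds \cite{CH}. Those proofs use harmonic analysis or a precise description of the resolvent. For random walks on trees and free groups, Lalley \cite{La1,La2} obtained saddle point approximations from the algebraic nature of the Green function. This is the closest precedent for \eqref{intro2}. Choosing $\lambda$ so that the mean equals $t$ is Cram\'er's classical device.

Multiplicativity of the Green function for $\lambda<\lambda_0$ is due to Ancona \cite{An}. Its extension to $\lambda_0$ is due to Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go} for random walks, and to Ledrappier and Lim \cite{LL} in negative curvature. The shell estimates, the relation $-\eta'\asymp\eta^3$, and the exponential decay of oscillations used in Section \ref{life} also come from this line of work. Finiteness of the Green function at the spectral radius of a non-amenable group goes back to Guivarc'h. We included proofs because the published statements do not cover arbitrary covers with boundary.

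The papers \cite{GL,Go,LL} give exact asymptotics for fixed $x$ and $y$, which Theorem \ref{main} does not. What is new here is the uniformity in $x$, $y$ and $t$. It comes from Theorem \ref{T} and the arguments of Section \ref{hk}.

Three cases remain open. When $d/t\to\infty$ we prove \eqref{intro1} but not \eqref{intro2}. We do not treat covers with infinitely many ends whose deck group is not hyperbolic, such as $\mathbb Z^n*\mathbb Z^n$ with $n\ge2$. Nor do we treat gluings that are not periodic. In particular, Theorem \ref{main} complements the main theorem of \cite{DS} and does not contain it.

\end{document}
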